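\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{fact}[subsection]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{notation}[subsection]{Notation}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\divi}{div}

\begin{document}

\title{There are no good recursive towers over $\F_2$ and $\F_3$}
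\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is no asymptotically good recursive tower of function fields over $\F_2$ or $\F_3$. Together with a construction of Bassa and Ritzenthaler, this shows that such towers exist over $\F_q$ precisely when $q>3$.

We regard a recursive tower as a finitely generated difference field, and study its rational places through Galois sets with a shift, as suggested by the difference Galois theory of Toma\v si\'c and Wibmer. The method also shows that every good recursive tower has an invariant pluricanonical differential and a rational limit. Hence a recursive tower can attain the Drinfeld--Vl\u adu\c t bound only if $q$ is a square.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Towers of function fields}

Let $k=\F_q$ be a finite field of characteristic $p$. A \emph{tower} over $k$ is a sequence
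$$
F_0\subseteq F_1\subseteq F_2\subseteq\cdots
$$
of function fields in one variable with full constant field $k$, in which every step is finite and separable and the genus $g_n$ of $F_n$ tends to infinity. If $N_n$ is the number of rational places of $F_n$, the \emph{limit} of the tower is
$$
\lambda=\lim_{n\to\infty}N_n/g_n ,
$$
and the tower is \emph{good} if $\lambda>0$. Good towers give lower bounds for Ihara's constant and are the source of asymptotically good algebraic geometry codes. Drinfeld and Vl\u adu\c t \cite{DV} proved that $\lambda\leq\sqrt q-1$. Serre \cite{Serre} used class field theory to show that good towers exist over every finite field, but his towers are not given by equations.

\subsection{Recursive towers}

Garcia and Stichtenoth \cite{GS95,GS96} discovered that a good tower can be obtained by iterating a single equation,
$$
F_n=k(x_0,\ldots,x_n),\qquad \Phi(x_i,x_{i+1})=0 .
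$$
When $\Phi(x_n,Y)$ is irreducible over $F_n$ for all $n$, the assignment $x_i\mapsto x_{i+1}$ is an endomorphism $\sigma$ of $\bigcup_nF_n$, and
$$
F_n=F_0\,\sigma(F_0)\cdots\sigma^n(F_0).
$$
We call a tower \emph{recursive} if it has this form for some $\sigma$ (\ref{def-rec}). This allows a base curve of any genus, recursions of any order, wild ramification, and reducible equations whose factors are chosen compatibly with the shift.

Over which finite fields is there a good recursive tower? The following was known; see \cite{Beelen-survey} for a survey.
\begin{enumerate}
\item If $q$ is a square, there are recursive towers with $\lambda=\sqrt q-1$ \cite{GS95,GS96}.
\item Bassa, Beelen, Garcia and Stichtenoth \cite{BBGS} constructed good recursive towers over all non-prime fields.
\item Lenstra \cite{Lenstra} showed that a Kummer construction of Garcia, Stichtenoth and Thomas cannot work over a prime field.
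\item Nevertheless, Bassa and Ritzenthaler \cite{BR} constructed good recursive towers over $\F_q$ for every $q>3$.
\end{enumerate}
This left the fields $\F_2$ and $\F_3$ open.

\subsection{Main results}

We settle the two remaining cases in the negative.

\begin{theorem*}[\ref{main}]
There is no good recursive tower over $\F_2$ or $\F_3$. Thus a good recursive tower over $\F_q$ exists if and only if $q>3$.
\end{theorem*}

For $\F_3$ we need a structure theorem, which holds over any finite field.

\begin{theorem*}[\ref{structure}, \ref{optimal}]
In a good recursive tower, only finitely many places of $F_0$ ramify, and $\lambda$ is a rational number. After a recoding, the shift fixes a non-zero pluricanonical differential. A recursive tower over $\F_q$ with $\lambda=\sqrt q-1$ exists if and only if $q$ is a square.
\end{theorem*}

Elkies \cite{Elkies} speculated that all optimal recursive towers are modular. We do not prove this, but the theorem confirms two features of the modular examples in general: the constant field has square order, and there is an analogue of the Hasse invariant.

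\subsection{Difference Galois theory and dynamics}

Toma\v si\'c and Wibmer \cite{TW} study an \'etale algebra over a difference field through the profinite set of its embeddings in a separable closure. This set carries a Galois action and a shift. Finitely presented algebras correspond to subshifts of finite type, and the limit degree corresponds to entropy. Over a more general base, the Galois group is replaced by a groupoid.

Their theorem does not apply to a tower as it stands, since $\sigma$ preserves neither $F_0$ nor its completions. We adapt the idea as follows.
\begin{enumerate}
\item To each place $P$ of $F_0$ we attach the Galois set of embeddings of the tower in a separable closure of the completion at $P$. The finite type property becomes the statement that the past and the future of an embedding are independent.
\item Independence forces the rational places to lie, up to measure zero, over the paths of a finite graph. The shift then generates a groupoid of isomorphisms between local fields. Its vertex group $\Gamma$ acts on $k(\!(z)\!)$, and we call it the \emph{holonomy group}.
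\item We show that $\Gamma$ fixes no non-zero polar part, that is, no non-zero element of $k(\!(z)\!)/k[\![z]\!]$.
\end{enumerate}
Over $\F_2$, every automorphism fixes the polar part $u=1/z$. Over $\F_3$, the invariant differential forces $\Gamma$ to fix one of $u$, $u^2$, $(u^3-u)^2$ for a suitable choice of $z$. This gives the main theorem.

\subsection{Earlier work on the ingredients}

The graph of a recursive tower was introduced by Beelen \cite{Beelen-graphs} and developed by Hallouin and Perret \cite{HP14,HP16}. Its ramified components are studied in Kuhn's thesis \cite{Kuhn}, and we claim no novelty for cases of Sections~\ref{s:local} and \ref{s:inv} that are covered by these works. The equality of degrees in \ref{standard} goes back to \cite{GS-skew}.

Lemma~\ref{one-divisor} is a version of the uniqueness theorem for finite complete sets of \cite{HP14}, \cite{Krish} and \cite{Bellaiche}. Krishnamoorthy \cite{Krish} related such sets to invariant pluricanonical forms when the correspondence is \'etale, and Beelen and Bouw \cite{BB} used differential equations to construct towers. Killing a coherent cohomology class by an additive polynomial in Frobenius is a standard device; see for instance \cite{HH}. Its use here, as an obstruction to holonomy groups, is to our knowledge new.

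\subsection{Scope}

If $\Phi(x_n,Y)$ is reducible over $F_n$, a factor has to be chosen at each step. Our non-existence theorem covers every eventually periodic sequence of choices (\ref{periodic}). Some definitions in the literature also allow aperiodic choices. The tower is then no longer determined by a finite recursion, and we prove nothing about it.

\subsection{Layout of the paper}

Section~\ref{s:diff} puts a recursive tower in a standard form; the proof is in Appendix~\ref{ap}. Section~\ref{s:local} constructs the holonomy group, and Section~\ref{s:inv} the invariant differential. Section~\ref{s:polar} proves the main theorem. The reader interested only in $\F_2$ needs nothing from Section~\ref{s:inv} beyond Lemma~\ref{one-divisor}.

\section{Towers as difference fields}\label{s:diff}

We fix the definitions and replace a recursive tower by one presented by a single correspondence of curves. For a tower $(F_n)$ we write $F=\bigcup_nF_n$.

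\begin{fact}[{\cite[Section 7.2]{Stichtenoth}}]\label{rates}
The sequence $N_n/[F_n:F_0]$ is non-increasing and the sequence $(g_n-1)/[F_n:F_0]$ is non-decreasing. If $\nu$ and $\gamma\in(0,\infty]$ are their limits, then $\lambda=\nu/\gamma$. So the tower is good if and only if $\nu>0$ and $\gamma<\infty$.
\end{fact}

\begin{definition}\label{def-rec}
A tower $(F_n)$ is \emph{recursive} if there is a $k$-algebra endomorphism $\sigma$ of $F$ such that $F_n=F_0\,\sigma(F_0)\cdots\sigma^n(F_0)$ for all $n$.
\end{definition}

In other words, $(F,\sigma)$ is a finitely generated difference field of transcendence degree one, filtered by order.

\begin{example}
Suppose that $F_n=k(x_0,\ldots,x_n)$ is a tower with $\Phi(x_n,x_{n+1})=0$ and with $\Phi(x_n,Y)$ irreducible over $F_n$ for all $n$. Then $\Phi(x_n,Y)$ is also irreducible over $k(x_1,\ldots,x_n)$. By induction, $x_i\mapsto x_{i+1}$ defines an isomorphism $F_n\to k(x_1,\ldots,x_{n+1})$, so the tower is recursive. The same argument applies to a correspondence on any curve whose iterated fibre products are irreducible, as in \cite{Elkies} and \cite{HP14}.
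\end{example}

\begin{remark}\label{periodic}
Let $\Phi$ be separable in $Y$, but possibly reducible over $F_n$. Say that the choice of factors is \emph{eventually periodic} if, for some $r\geq0$ and $m\geq1$, the assignment $x_i\mapsto x_{i+m}$ defines an endomorphism of $k(x_r,x_{r+1},\ldots)$. The fields $k(x_r,\ldots,x_{r+m(n+1)})$ then form a recursive tower. They have bounded index in $F_{r+m(n+1)}$, so this tower is good if $(F_n)$ is.
\end{remark}

\begin{notation}
Let $F^*$ be the inversive closure of $(F,\sigma)$, that is, the smallest difference field containing $F$ on which $\sigma$ is bijective. For integers $i\leq j$, the \emph{window} of length $j-i$ is
$$
F_{[i,j]}=\sigma^i(F_0)\cdots\sigma^j(F_0)=\sigma^i(F_{j-i}).
$$
It is $k$-isomorphic to $F_{j-i}$. The \emph{past} is $F^-=\bigcup_nF_{[-n,0]}$ and the \emph{future} is $F^+=F$.
\end{notation}

The next result is the analogue of recoding a subshift of finite type as the shift of a graph.

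\begin{proposition}[Standard form]\label{standard}
Given a good recursive tower, we can pass to a subsequence and change $\sigma$ so as to obtain a recursive tower with the following properties, for some integer $d\geq2$.
\begin{enumerate}
\item If $E\subseteq E'$ are windows of lengths $r\leq r'$, then $E'/E$ is separable of degree $d^{r'-r}$.
\item For $i\leq j\leq l$, the windows $F_{[i,j]}$ and $F_{[j,l]}$ are linearly disjoint over $F_{[j,j]}$. In particular, $F^*=F^-\otimes_{F_0}F^+$.
\end{enumerate}
\end{proposition}

Passing to a subsequence does not change $\lambda$. From now on, unless stated otherwise, $(F_n)$ is a good recursive tower in standard form.

\begin{notation}
Write $K=F_0$. Let $X$ and $Z$ be the smooth projective curves with function fields $K$ and $F_1$. The inclusion $K\to F_1$ and the map $\sigma:K\to F_1$ give separable morphisms
$$
X\xleftarrow{\ \alpha\ }Z\xrightarrow{\ \beta\ }X
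$$
of degree $d$, with different divisors $R_\alpha$ and $R_\beta$. The \emph{graph of the tower} has the places of $X$ as vertices and the places of $Z$ as edges. The edge $Q$ joins $\alpha(Q)$ to $\beta(Q)$. Connectedness refers to the underlying undirected graph.
\end{notation}

\begin{lemma}\label{no-invariants}
Let $w\in K$. If $\sigma(w)-w\in k$, or if $w\neq0$ and $\sigma(w)/w\in k$, then $w\in k$.
\end{lemma}

\begin{proof}
Suppose $w\notin k$. Then $t=w^q-w$, respectively $t=w^{q-1}$, is non-constant and fixed by $\sigma$. All the fields $\sigma^i(K)$ are isomorphic to $K$ over $k(t)$. They therefore lie in the normal closure of the finite extension $K/k(t)$. This contradicts $[F:K]=\infty$.
\end{proof}

\section{Galois theory at a place}\label{s:local}

In this section we describe where the rational places of the tower come from, and define the holonomy group.

\subsection{Local Galois sets}

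For a place $P$ of $K$, let $K_P$ be the completion and $K_P^s$ a separable closure of it. For a separable algebraic extension $L/K$, put
$$
Y_P(L)=\Hom_K(L,K_P^s).
$$
This is a profinite set with an action of $\Gal(K_P^s/K_P)$. We give it the probability measure that is uniform on $Y_P(L')$ for every finite subextension $L'/K$. The measure is Galois invariant.

For $y\in Y_P(L)$, let $M_y=K_P\cdot y(L)$. For a field $K_P\subseteq M\subseteq K_P^s$, define
$$
\varphi(M)=\begin{cases}1/[M:K_P]&\text{if $M/K_P$ is finite and $M$ has residue field $k$,}\\ 0&\text{otherwise.}\end{cases}
$$
If $M\subseteq M'$, then $\varphi(M')\leq\varphi(M)$, and $\varphi(M')=\varphi(M)>0$ forces $M'=M$.

\begin{lemma}\label{counting}
For each of $L=F^+$, $F^-$ and $F^*$, we have
$$
\nu=\sum_{P\in X(k)}\int_{Y_P(L)}\varphi(M_y)\,dy .
$$
\end{lemma}

\begin{proof}
First let $L'/K$ be finite and separable. The places of $L'$ over $P$ correspond to the Galois orbits in $Y_P(L')$. The orbit of $y$ has $[M_y:K_P]$ elements, and $M_y$ is the completion at the corresponding place. So the right-hand side for $L'$ is the number of rational places of $L'$ divided by $[L':K]$. For a window of length $n$ containing $K$, this is $N_n/d^n$.

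Now let $L'$ run through an increasing sequence of windows with union $L$. The integrand decreases pointwise to the integrand for $L$, and we apply dominated convergence.
\end{proof}

\begin{proposition}\label{local-fields}
There are a non-empty set $S\subseteq X(k)$ and finite totally ramified Galois extensions $M_P/K_P$, for $P\in S$, with the following properties.
\begin{enumerate}
\item If $P\in S$, then $M_y=M_P$ for almost all $y\in Y_P(F^*)$ and for almost all $y\in Y_P(F^+)$.
\item If $P\notin S$, then $\varphi(M_y)=0$ for almost all $y\in Y_P(F^*)$.
\item With $e_P=[M_P:K_P]$, we have $\nu=\sum_{P\in S}1/e_P$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \ref{standard}(2), $Y_P(F^*)=Y_P(F^-)\times Y_P(F^+)$ with the product measure, and $M_{(x,y)}=M_xM_y$. We have $\varphi(M_xM_y)\leq\varphi(M_x)$ and $\varphi(M_xM_y)\leq\varphi(M_y)$. By \ref{counting}, these three functions have the same total integral. Hence, for every $P$,
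\begin{equation}\label{eq-phi}
\varphi(M_x)=\varphi(M_xM_y)=\varphi(M_y)\qquad\text{for almost all }(x,y).
\end{equation}
Let $S$ be the set of places $P$ such that $\varphi(M_y)>0$ on a subset of $Y_P(F^+)$ of positive measure. It is contained in $X(k)$, it is non-empty because $\nu>0$, and (2) holds.

Let $P\in S$. Whenever the common value in \eqref{eq-phi} is positive, we have $M_x=M_xM_y=M_y$. By Fubini's theorem, there is a $y_0$ with $\varphi(M_{y_0})>0$ such that $M_x=M_{y_0}$ for almost all $x$. Put $M_P=M_{y_0}$. The common value in \eqref{eq-phi} is then positive almost everywhere, and (1) follows.

The field $M_P$ is finite over $K_P$ with residue field $k$. It is Galois over $K_P$ because the measure is Galois invariant. Finally, (3) follows from \ref{counting}.
\end{proof}

Each $M_P$ is isomorphic to $k(\!(z)\!)$. We write $\cO_P$ for its valuation ring.

\begin{proposition}\label{edges}
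Let $Q$ be an edge, with $P=\alpha(Q)$ and $P'=\beta(Q)$. Then $P\in S$ if and only if $P'\in S$. In this case, there are a $K$-embedding $j_Q:F_1\to M_P$ inducing the place $Q$ and a continuous $k$-isomorphism
$$
h_Q:M_{P'}\to M_P\qquad\text{with}\qquad h_Q|_K=j_Q\circ\sigma .
$$
\end{proposition}

\begin{proof}
Let $\Omega$ be a separable closure of the completion $(F_1)_Q$. Through the inclusion $K\to F_1$, it is a separable closure of $K_P$. Through $\sigma:K\to F_1$, it is a separable closure of $K_{P'}$.

Consider the set $Y_Q$ of embeddings $F^*\to\Omega$ extending $F_1\to\Omega$, with its uniform measure. It is a subset of $Y_P(F^*)$. The map $y\mapsto y\circ\sigma$ identifies it with a subset of $Y_{P'}(F^*)$. Both subsets have measure $1/d$, and both induced measures are multiples of the uniform one. In both descriptions, the local field attached to $y$ is the same subfield $(F_1)_Q\cdot y(F^*)$ of $\Omega$.

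If one of $P$, $P'$ lies in $S$, this subfield is a local field with residue field $k$ for almost all $y\in Y_Q$. By \ref{local-fields}(2), the other place lies in $S$ too. By \ref{local-fields}(1), $M_P$ and $M_{P'}$ are then identified with the same subfield of $\Omega$, and it contains $F_1$. This gives $j_Q$ and $h_Q$.
\end{proof}

Thus $S$ is a union of connected components of the graph. We will see in \ref{one-divisor} that it is connected.

\begin{definition}\label{holonomy}
The \emph{holonomy groupoid} has objects $M_P$ for $P\in S$. It is generated by the groups $\Gal(M_P/K_P)$ and the isomorphisms $h_Q$. Fix $P_0\in S$, and write $M=M_{P_0}$ and $\cO=\cO_{P_0}$. The \emph{holonomy group} $\Gamma$ is the automorphism group of $M$ in this groupoid.

The \emph{tangent character} $\chi:\Gamma\to k^\times$ is defined by $h(z)\equiv\chi(h)z \bmod z^2$, where $z$ is any uniformiser of $M$.
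\end{definition}

\section{Invariant divisors and differentials}\label{s:inv}

Here we use the finiteness of $\gamma$ to construct a differential fixed by $\sigma$. Divisors may have real coefficients. We call a divisor $\Delta$ on $X$ \emph{invariant} if $\alpha^*\Delta=\beta^*\Delta$. Put
$$
\Theta=\sum_{P\in S}\frac1{e_P}\,P ,
$$
so that $\deg\Theta=\nu$.

\begin{lemma}\label{one-divisor}
The invariant divisors are exactly the real multiples of $\Theta$. The set $S$ is connected.
\end{lemma}

\begin{proof}
Let $Q$ be an edge over $S$. By \ref{edges}, its coefficient in both $\alpha^*\Theta$ and $\beta^*\Theta$ is $1/[M_{\alpha(Q)}:(F_1)_Q]$. So $\Theta$ is invariant, and so is its restriction to each connected component of $S$. It remains to prove that every invariant divisor $\Delta$ is a multiple of $\Theta$.

Invariance is a linear condition with integer coefficients, so we may assume that $\Delta$ has rational coefficients. Subtracting a multiple of $\Theta$, we may assume that $\deg\Delta=0$. The class number of $K$ is finite, so a positive multiple of $\Delta$ is the divisor of some $w\in K^\times$. Then $\sigma(w)/w$ has no zeros or poles. By \ref{no-invariants}, $w$ is constant, so $\Delta=0$.
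\end{proof}

\subsection{The limiting different}\label{limit-different}

For windows $E\subseteq E'$, define an effective divisor of $E$ by
$$
D(E'/E)=\frac1{[E':E]}\Nm_{E'/E}\Diff(E'/E).
$$
By transitivity of the different, it increases with $E'$. If $E$ and $E'$ have lengths $r$ and $n$, the Hurwitz formula gives
$$
\deg D(E'/E)=\frac{2g_n-2}{d^{n-r}}-(2g_r-2).
$$
Let $E'$ run through an increasing sequence of windows whose lengths tend to infinity. Then $D(E'/E)$ converges coefficientwise to a formal sum of places with non-negative real coefficients. This sum is a priori infinite, but it has the finite degree $2d^r\gamma-(2g_r-2)$.

The limit does not depend on the sequence. Indeed, it is bounded above by the limit along a sequence with union $F^*$, and the two have the same finite degree. We denote it by $D(E)$, and put $D=D(K)$. The isomorphism $\sigma$ carries $D$ to $D(\sigma K)$.

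\begin{proposition}\label{different}
The sum $D$ has finite support and rational coefficients. It satisfies
\begin{equation}\label{eq-D}
\alpha^*D-R_\alpha=\beta^*D-R_\beta .
\end{equation}
\end{proposition}

\begin{proof}
By \ref{standard}, $F_{[0,n]}=F_1\otimes_{\sigma K}F_{[1,n]}$. We compute the different of $F_{[0,n]}/\sigma K$ in two ways. As divisors of $F_{[0,n]}$,
$$
\Diff(F_{[0,n]}/F_1)+\Diff(F_1/\sigma K)=\Diff(F_{[0,n]}/F_{[1,n]})+\Diff(F_{[1,n]}/\sigma K).
$$
Take the norm to $F_1$ and divide by $d^{n-1}$. Norms commute with linearly disjoint base change. Identifying $\sigma K$ with $K$, we obtain
$$
D(F_{[0,n]}/F_1)+R_\beta=\varepsilon_n+\beta^*D(F_{[1,n]}/\sigma K),
$$
where $\varepsilon_n$ is effective and
$$
\deg\varepsilon_n=\frac{(2g_n-2)-d(2g_{n-1}-2)}{d^{n-1}}\longrightarrow 2d\gamma-2d\gamma=0 .
$$
In the limit, $D(F_1)=\beta^*D-R_\beta$. The same computation with $F_{[-n,1]}=F_{[-n,0]}\otimes_KF_1$ gives $D(F_1)=\alpha^*D-R_\alpha$. This proves \eqref{eq-D}.

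Call an edge \emph{ramified} if $\alpha$ or $\beta$ is ramified at it, and let $T$ be the finite set of endpoints of ramified edges. By \eqref{eq-D}, the coefficients of $D$ at the two ends of an unramified edge are equal.

Suppose that $P$ lies in the support of $D$. Then some place of some window $F_{[-n,n]}$ is ramified over $P$. Its restrictions to the fields $F_{[i,i+1]}=\sigma^i(F_1)$ define a path through $P$. This path contains a ramified edge, since unramified extensions are stable under base change and composition. So $P$ is joined to a vertex of $T$ by a possibly empty chain of unramified edges. Hence the coefficients of $D$ take finitely many values. As $D$ has finite degree, its support is finite.

Now \eqref{eq-D} is a finite linear system with integer coefficients, so it has a solution $D'$ with rational coefficients. By \ref{one-divisor}, $D=D'+c\,\Theta$ for some real $c$. For $P\in S$, the coefficient of $P$ in $D(F_n/K)$ is the integral over $Y_P(F_n)$ of the different exponent of $M_y/K_P$ divided by its ramification index. By \ref{local-fields}(1) and monotone convergence, the coefficient of $P$ in $D$ is the different exponent of $M_P/K_P$ divided by $e_P$. This is rational, so $c$ is rational.
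\end{proof}

A \emph{differential of weight $\ell$} is an element of $\Omega_{K/k}^{\otimes\ell}$. It is \emph{invariant} if $\alpha^*\omega=\beta^*\omega$, that is, if $\sigma(\omega)=\omega$.

\begin{theorem}\label{structure}
In a good recursive tower, only finitely many places of $F_0$ ramify, and $\lambda$ is rational. If the tower is in standard form, there is a non-zero invariant differential $\omega$ of some weight $\ell\geq1$ with
$$
\divi\omega=\ell\Bigl(\frac2\lambda\,\Theta-D\Bigr).
$$
\end{theorem}

\begin{proof}
Passing to standard form replaces $F_0$ by a finite separable extension and does not change $F$ or $\lambda$. So we may assume standard form throughout. The ramified places lie in the support of $D$, which is finite. The numbers $\nu=\deg\Theta$ and $2\gamma=2g_0-2+\deg D$ are rational, hence so is $\lambda=\nu/\gamma$.

The divisor $\frac2\lambda\Theta-D$ has rational coefficients and degree $2g_0-2$. The class number is finite, so for some $\ell\geq 1$ there is a differential $\omega$ of weight $\ell$ with the stated divisor. By \eqref{eq-D} and the invariance of $\Theta$,
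$$
\divi\alpha^*\omega=\alpha^*\divi\omega+\ell R_\alpha=\beta^*\divi\omega+\ell R_\beta=\divi\beta^*\omega .
$$
So $\beta^*\omega/\alpha^*\omega\in k^\times$. Replace $\omega$ by $\omega^{q-1}$.
\end{proof}

\begin{corollary}\label{optimal}
A recursive tower over $\F_q$ with $\lambda=\sqrt q-1$ exists if and only if $q$ is a square.
\end{corollary}

\begin{proof}
If $q$ is not a square, then $\sqrt q-1$ is positive and irrational. If $q$ is a square, take the tower of \cite{GS96}.
\end{proof}

\begin{corollary}\label{prime-weight}
The holonomy group $\Gamma$ fixes a non-zero element of $(M\,dz)^{\otimes\ell}$ for some $\ell\geq1$ prime to $p$.
\end{corollary}

\begin{proof}
Choose a non-zero invariant differential $\omega=w\,(dt)^\ell$ of least weight $\ell\geq1$, where $t$ is a separating element of $K$. Suppose that $p\mid\ell$. Then $\sigma(w)/w=(dt/d\sigma(t))^\ell$ is a $p$-th power in $F_1$, so $dw/w$ is an invariant differential of weight one. By minimality, $dw=0$. Hence $w$ is a $p$-th power and $\omega=\omega_1^p$. The differential $\omega_1$ is invariant and has smaller weight, a contradiction. So $p\nmid\ell$.

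The image of $\omega$ in each $M_P$ is non-zero, since $M_P/K_P$ is separable. It is fixed by $\Gal(M_P/K_P)$. Moreover, $h_Q(\omega)=j_Q(\sigma\omega)=j_Q(\omega)=\omega$. So the whole groupoid preserves $\omega$.
\end{proof}

\section{Polar parts}\label{s:polar}

We first prove a global obstruction. We then show by a local computation that it cannot be avoided over $\F_2$ and $\F_3$.

\begin{theorem}\label{no-polar}
The holonomy group $\Gamma$ fixes no non-zero element of $M/\cO$.
\end{theorem}

\begin{proof}
Suppose that $\pi\in M/\cO$ is non-zero and fixed by $\Gamma$. As $S$ is connected, we can transport $\pi$ along the holonomy groupoid. We obtain well-defined non-zero elements $\pi_P\in M_P/\cO_P$, for $P\in S$, which are fixed by $G_P=\Gal(M_P/K_P)$ and satisfy $h_Q(\pi_{\beta(Q)})=\pi_{\alpha(Q)}$. Put
$$
W=\bigoplus_{P\in S}(M_P/\cO_P)^{G_P},
$$
and let $W_0\subseteq W$ be the image of the ring of functions in $K$ that are regular outside $S$.

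We claim that $W/W_0$ is finite. By the Riemann--Roch theorem, $W_0$ has finite index in the image of $\bigoplus_{P\in S}K_P$. So it suffices to show that the image of $K_P$ has finite index in $(M_P/\cO_P)^{G_P}$. Choose $\theta\in\cO_P$ with $b=\Tr_{M_P/K_P}(\theta)\neq0$. If $x\in M_P$ is $G_P$-invariant modulo $\cO_P$, then
$$
\Tr_{M_P/K_P}(\theta x)=\sum_{g\in G_P}g(\theta)g(x)\equiv bx \pmod{\cO_P}.
$$
Hence $x\in K_P+b^{-1}\cO_P$. Since $b^{-1}\cO_P/\cO_P$ is finite, the claim follows.

The $p$-th power map is additive and preserves $\cO_P$, so it acts on $W$. By the claim, two of the elements $(\pi_P^{p^i})_{P\in S}$, for $i\geq 0$, are congruent modulo $W_0$. Thus there are $i>j$ and a function $w\in K$, regular outside $S$, such that
$$
w\equiv\pi_P^{p^i}-\pi_P^{p^j}\pmod{\cO_P}\qquad\text{for all }P\in S .
$$
The two terms on the right have poles of different orders, so $w$ is not constant.

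Now consider $\sigma(w)-w\in F_1$, and let $Q$ be an edge. If the ends of $Q$ are not in $S$, both $w$ and $\sigma(w)$ are regular at $Q$. Otherwise both ends are in $S$, by \ref{edges}. With $P=\alpha(Q)$ we then have
$$
j_Q(\sigma w)=h_Q(w)\equiv\pi_P^{p^i}-\pi_P^{p^j}\equiv j_Q(w)\pmod{\cO_P}.
$$
So $\sigma(w)-w$ has no poles and lies in $k$. This contradicts \ref{no-invariants}.
\end{proof}

\begin{proposition}\label{normal-form}
Let $p$ be an odd prime and $M=\F_p(\!(z)\!)$. Let $\Gamma$ be a group of continuous automorphisms of $M$ whose tangent character takes values in $\{\pm1\}$. Suppose that $\Gamma$ fixes a non-zero differential $\omega$ of weight $\ell$ prime to $p$. Then $\Gamma$ fixes a non-zero element of $M/\cO$.
\end{proposition}

\begin{proof}
We use as coordinate an element $u$ with a simple pole, and write
$$
\omega=c\,u^s\bigl(1+a\,u^{-1}+O(u^{-2})\bigr)(du)^\ell,\qquad c\in\F_p^\times,\ s\in\Z,\ a\in\F_p .
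$$
Let $i\geq1$. Substituting $u+b\,u^{1-i}+O(u^{-i})$ for $u$ multiplies any differential of this shape by
\begin{equation}\label{eq-subst}
1+\bigl(s+\ell(1-i)\bigr)b\,u^{-i}+O(u^{-i-1}).
\end{equation}
Every $h\in\Gamma$ satisfies $h(u)=\epsilon u+b+O(u^{-1})$ with $\epsilon=\pm1$ and $b\in\F_p$. Comparing the second coefficients in $h(\omega)=\omega$ gives
\begin{equation}\label{eq-a}
a=\epsilon(a+sb).
\end{equation}

\emph{Case 1: $p\nmid s$.} By \eqref{eq-subst} with $i=1$, we can translate $u$ so that $a=0$. Then \eqref{eq-a} gives $b=0$ for all $h\in\Gamma$. Hence $h(u^2)=u^2+O(1)$, and the class of $u^2$ is fixed.

\emph{Case 2: $p\mid s$ and $a\neq0$.} Then \eqref{eq-a} gives $\epsilon=1$ for all $h\in\Gamma$, and the class of $u$ is fixed.

\emph{Case 3: $p\mid s$ and $a=0$.} Put
$$
\omega_0(u)=c\,(u^p-u)^{s/p}(du)^\ell .
$$
Since $p\geq3$, we have $\omega=\omega_0(u)(1+O(u^{-2}))$. For $2\leq i\leq p$, the coefficient $s+\ell(1-i)$ in \eqref{eq-subst} is non-zero in $\F_p$. So, by successive changes of $u$ for $i=2,\ldots,p$, we can arrange that
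$$
\omega=\omega_0(u)\bigl(1+O(u^{-p-1})\bigr).
$$
Let $h\in\Gamma$, and write $h(u)=\epsilon u'+b$ with $u'=u+O(u^{-1})$. Because $\epsilon,b\in\F_p$,
$$
h(u^p-u)=\epsilon\,(u'^{\,p}-u').
$$
The equation $h(\omega)=\omega$ therefore gives $\omega_0(u')=\pm\,\omega_0(u)(1+O(u^{-p-1}))$, and the leading coefficients show that the sign is $+$. Applying \eqref{eq-subst} again for $i=2,\ldots,p$, we conclude that $u'=u+O(u^{-p})$.

For $v=u^p-u$, this means that $h(v)=\epsilon v+O(u^{-p})$. As $v$ has a pole of order $p$, we get $h(v^2)=v^2+O(1)$. So the class of $v^2$ is fixed.
\end{proof}

\begin{theorem}\label{character}
The tangent character of a good recursive tower in standard form is non-trivial. If $q$ is an odd prime, its image has at least three elements.
\end{theorem}

\begin{proof}
If $\chi$ is trivial, then $h(1/z)\equiv1/z \pmod{\cO}$ for all $h\in\Gamma$, contrary to \ref{no-polar}. Suppose that $q$ is an odd prime and $\chi(\Gamma)\subseteq\{\pm1\}$. By \ref{prime-weight} and \ref{normal-form}, $\Gamma$ fixes a non-zero element of $M/\cO$, again contrary to \ref{no-polar}.
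\end{proof}

The existence half of the main theorem is the following.

\begin{fact}[{\cite{BR}}]\label{BR}
For every prime power $q>3$, there is a good recursive tower over $\F_q$.
\end{fact}

\begin{theorem}\label{main}
A good recursive tower over $\F_q$ exists if and only if $q>3$.
\end{theorem}

\begin{proof}
Suppose that there is a good recursive tower over $\F_q$. By \ref{standard}, we may assume that it is in standard form. Its tangent character takes values in $\F_q^\times$, which has one element for $q=2$ and two for $q=3$. Both cases are excluded by \ref{character}. The converse is \ref{BR}.
\end{proof}

\begin{example}
The condition $\nu>0$ alone can be met over both fields. Consider the recursions
$$
x_{n+1}^2+x_{n+1}=x_n^3+x_n\quad\text{over }\F_2,\qquad\qquad x_{n+1}^2=x_n+1-x_n^{-1}\quad\text{over }\F_3 .
$$
In each of them the pole of $x_0$ is totally ramified, so all steps have degree $2$. The places $x_0=0,1$, respectively $x_0=\pm1$, split completely. Hence $\nu\geq2$, and \ref{main} shows that $\gamma=\infty$.
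\end{example}

\appendix

\section{Proof for Section~\ref{s:diff}}\label{ap}

\begin{proof}[Proof of \ref{standard}]
We proceed in three steps.

\emph{Separability.} Let $t$ be a separating element of $F_0$. Then $F/k(t)$ is separable. Since $F/F_1$ is separable, an element of $F_1$ that is a $p$-th power in $F$ is already one in $F_1$. So we can write $\sigma(t)=t_1^{p^a}$, where $t_1$ is a separating element of $F_1$, and hence of $F$. The field $\sigma(F)$ is separable over $k(\sigma t)\subseteq F^{p^a}$, while $F$ is purely inseparable over $F^{p^a}$. Therefore $\sigma(F)\subseteq F^{p^a}$.

Define a ring endomorphism $\tau$ of $F$ by $\tau(x)=\sigma(x)^{1/p^a}$. It satisfies $\tau(k)=k$ and $\tau(t)=t_1$, so $F/\tau(F)$ is separable. For $i\leq n$, the field $\tau^i(F_0)$ is a purely inseparable extension of $\sigma^i(F_0)\subseteq F_n$. It lies in $F$, which is separable over $F_n$, so it lies in $F_n$. Thus
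$$
F_n=F_0\,\tau(F_0)\cdots\tau^n(F_0).
$$
With $m=[k:\F_p]$, the map $\tau^m$ is $k$-linear, and it makes $(F_{m(n+1)})_n$ a recursive tower. So we may assume that $F/\sigma(F)$ is separable. Then all inclusions of windows are separable.

\emph{The limit degree.} We have $F_{n+1}=F_n\,\sigma(F_n)$ and $\sigma(F_{n-1})\subseteq F_n$. Hence
$$
[F_{n+1}:F_n]\leq[\sigma(F_n):\sigma(F_{n-1})]=[F_n:F_{n-1}].
$$
These degrees are therefore eventually equal to an integer $d$, the limit degree of \cite[Section 4.3]{Levin}. We have $d\geq2$ because $F/F_0$ is infinite. After discarding finitely many fields of the tower, $[F_{n+1}:F_n]=d$ for all $n$. For $i\leq j\leq l$, we then have
$$
[F_{[i,l]}:F_{[i,j]}]=d^{l-j}=[F_{[j,l]}:F_{[j,j]}],
$$
which proves (2).

\emph{Equality of degrees.} Put $d'=[F_1:\sigma(F_0)]$. By (2), $[F_{[i,j]}:F_{[i+1,j]}]=d'$ whenever $i<j$. In particular, $F_n$ is a separable extension of degree $d'$ of $\sigma(F_{n-1})\cong F_{n-1}$. It follows that
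$$
N_n\leq d'N_{n-1}\qquad\text{and}\qquad g_n-1\geq d'(g_{n-1}-1).
$$
Since $\nu>0$, the first inequality gives $d\leq d'$. Since $g_n\to\infty$ and $\gamma<\infty$, the second gives $d'\leq d$. So $d'=d$, which proves (1).
\end{proof}

\end{document}
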